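\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\eps}{\varepsilon}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand{\Ran}{\operatorname{Ran}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}

\title[Dirichlet eigenmodes in almost optimal time]{Computation of high frequency Dirichlet eigenmodes in almost optimal time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\RR^d$, $d\ge2$, be a smooth bounded domain, and let $N=k^{d-1}$. About $N$ Dirichlet eigenfrequencies lie in $[k,k+1]$, and the boundary data of each mode consist of about $N$ numbers. For star-shaped $\Omega$, the methods of Vergini--Saraceno and Barnett--Hassell approximate them all in $O(N^3)$ operations. We prove that $O(N^{2+\eps})$ operations suffice, for every smooth domain and with errors smaller than any given power of $1/k$. Up to the factor $N^\eps$ this is the size of the output. In exact arithmetic no assumption on the spectrum is needed. With $O(\log k)$ bits of precision, the same cost yields every eigenpair having at most $k^{o(1)}$ neighbours at the scale of the mean level spacing. Both results come from a unitary matrix, of order $N$ up to logarithms, whose eigenphases depend exactly linearly on the eigenvalues in the window and which can be applied stably in $O(N^{1+\eps})$ operations.
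\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\RR^d$, $d\ge2$, be a bounded domain with $C^\infty$ boundary and outward normal $\nu$. We consider the eigenfrequencies $0<k_1\le k_2\le\cdots$ and orthonormal eigenmodes $\phi_j$ of the problem
\begin{equation}\label{e:evp}
(\Delta+k_j^2)\phi_j=0\quad\text{in }\Omega,\qquad \phi_j=0\quad\text{on }\partial\Omega .
\end{equation}
The task is to compute those with $k_j\in[k,k+1]$, for large $k$. It arises in the modelling of resonant cavities and in numerical studies of quantum chaos; see \cite{Nigam} for a survey of methods and \cite{OL} for current software. Throughout, $N:=k^{d-1}$. By Weyl's law a unit window contains of order $N$ eigenfrequencies on average. By Green's formula each mode is determined by $\partial_\nu\phi_j$, which takes of order $N$ samples to resolve. An algorithm that returns these samples must therefore spend of order $N^2$ operations on a window.

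The methods in use are of three kinds.
\begin{enumerate}
\item[A.] \emph{Discretization of the volume} has at least of order $k^d$ unknowns, so that merely storing the modes of a window costs $kN^2$.
\item[B.] \emph{Boundary methods with a root search} \cite{BT,ZB} have of order $N$ unknowns. They factor dense matrices at many frequencies and cost $O(N^3)$ per mode.
\item[C.] \emph{Linearized boundary methods} obtain a whole window from one dense matrix problem, at cost $O(N^3)$ per window. The first was the scaling method of Vergini and Saraceno \cite{VS}. Barnett and Hassell \cite{BH} gave a method of this kind with rigorous error bounds, based on the spectral flow of a weighted Neumann-to-Dirichlet (NtD) map. Both need $\Omega$ to be star-shaped. The eigenfrequency error in \cite{BH} is a power of the window width, and the eigenmode estimates assume that $d=2$ and that the eigenvalue is separated from its neighbours. Contour integral methods \cite{Beyn} also treat many eigenvalues at once, using dense factorizations at complex frequencies.
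\end{enumerate}
Barnett and Hassell ask in their concluding section whether fast multipole methods and iterative solvers can reduce the cost further in the oscillatory regime, and whether star-shapedness can be dispensed with.

Fast summation by itself does not settle this. It applies a layer potential in almost linear time \cite{Rokhlin}, but the NtD map involves the \emph{inverse} of such an operator. For the standard integral equations the known bounds on iteration counts grow like a power of $k$ \cite{GMS,MGSS}; see \cite{YingDir} for a preconditioner that performs well in experiments. As far as we know, the published literature contains no bound for general smooth domains that beats dense linear algebra on matrices of order $N$. We show here that the lower bound $N^2$ is attained, up to a factor $N^\eps$, for every smooth domain.

The domain is fixed, and is given by finitely many boundary charts whose derivatives can be evaluated to $s$ bits in time polynomial in $s$. The frequency $k$ is given with $O(\log k)$ bits. Fix $A,\eps>0$ and a set of at most $N^{1+\eps/2}$ nodes on $\partial\Omega$. Individual modes in a tight cluster are ill-determined, so we express accuracy as follows.

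\begin{defn}\label{d:compute}
A list of numbers $\hat k_i$ and functions $\hat f_i$ on the nodes \emph{computes the eigenpairs $j\in\mathcal J$} if there are orthonormal functions $u_i$, each a linear combination of the $\phi_j$ with $|k_j-k|\le4$, such that
\begin{enumerate}
\item[(i)] $\|(\Delta+\hat k_i^2)u_i\|_{L^2(\Omega)}\le k^{-A}$;
\item[(ii)] $|\hat f_i-\partial_\nu u_i|\le k^{-A}$ at every node;
\item[(iii)] every $\phi_j$ with $j\in\mathcal J$ is within $k^{-A}$ of the span of the $u_i$ in $L^2(\Omega)$.
\end{enumerate}
\end{defn}

Thus no mode is spurious, and none in $\mathcal J$ is missed. If $j\in\mathcal J$ and $k_j$ is simple and at distance at least $k^{-B}$ from the other eigenfrequencies, then by taking $A$ large we obtain $k_j$ and $\partial_\nu\phi_j$ themselves, the latter up to a phase, to any algebraic accuracy.

\begin{theorem}\label{t:main}
For every such $\Omega$, $A$ and $\eps$ there are randomized algorithms which, for all large $k$, do the following with probability at least $1-k^{-A}$.
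\begin{enumerate}
\item[(a)] Compute all eigenpairs with $k_j\in[k,k+1]$ in $O(N^{2+\eps})$ operations of exact arithmetic.
\item[(b)] Given $\eta\in[1/N,1]$ and an integer $1\le m\le N$, compute all eigenpairs with $k_j\in[k,k+1]$ and
\begin{equation}\label{e:sparse}
\#\{i:\ |k_i-k_j|\le\eta/N\}\le m
\end{equation}
in $O(m^2\eta^{-1}N^{2+\eps})$ bit operations, using numbers of $O(\log k)$ bits.
\end{enumerate}
\end{theorem}

In (a), the field operations, square roots, comparisons and random draws have unit cost. In (b), condition \eqref{e:sparse} concerns only the eigenvalue in question, and the algorithm is not told which eigenvalues satisfy it. The case $m=1$ corresponds to the absence of spectral concentration assumed in \cite{BH}. If the local statistics are Poisson or of random matrix type, one expects \eqref{e:sparse} to hold for \emph{all} $j$ with $\eta=1$ and $m=O(\log k)$. We do not prove this, and we do not obtain the cost $N^{2+\eps}$ in finite precision for clusters whose size is a power of $k$.

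Both parts rest on the following exact linearization, which is unconditional.

\begin{theorem}\label{t:unitary}
For all large $k$ there is a unitary matrix $M$ of order $O(N\log^6k)$ whose eigenphases in $(\frac23,\frac73)$ are, with multiplicity, exactly the numbers
\begin{equation}\label{e:phase}
\alpha_j=1+\frac{k_j^2-k^2}{3k}
\end{equation}
in that interval. For all $A,\eps>0$, the matrices $M$ and $M^*$ can be applied to a unit vector with error $k^{-A}$ in $O(N^{1+\eps})$ bit operations, including all precomputation.
\end{theorem}

The proof has the following ingredients.
\begin{itemize}
\item In section~\ref{s:layer} we reduce the resolvent to an equation on the lattice points in a thin layer around the boundary. Its free part is applied by a butterfly algorithm \cite{MB,Ying,KM}.
\item In section~\ref{s:est} we bound the mass of a quasimode in the layer from above and below. The method is that of Rellich and Morawetz, and the bounds are close relatives of those for normal derivatives in \cite{HT,BH11}.
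\item In section~\ref{s:sweep} we split the free resolvent into $2d$ one-way pieces, each triangular up to a bounded term. Forward substitution in these pieces gives a preconditioned system whose condition number is $O(\log k)$ at unit distance from the spectrum. Glancing rays need no separate treatment. Directional sweeps go back to \cite{KB,EY,LS}, and we combine them by the stable decomposition argument of additive Schwarz theory \cite{TW}.
\item In section~\ref{s:unitary} we construct $M$. It can be regarded as an exact counterpart of Bogomolny's semiclassical transfer operator \cite{Bog}.
\item In section~\ref{s:extract} we diagonalize $M$. For (b) we use a form of filter diagonalization \cite{WN}, and for (a) the Lanczos process together with Minami's estimate \cite{Minami}.
\end{itemize}
Section~\ref{s:conc} lists some open questions. The two discretization lemmas are proved in the appendices. Our results are asymptotic: we have not optimized constants or implemented the algorithms.

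\section{Reduction to a boundary layer}\label{s:layer}

\subsection{Scaling and weights}
Constants may depend on $\Omega$ and on the orders of accuracy, but not on $k$ or the spectral parameter. A quantity is \emph{negligible} if it is $O(k^{-A})$ for every $A$. In a factor $k^{O(\delta)}$ the implied constant depends only on $d$. All cutoff functions are built explicitly from $\exp(-s^{-2})$. They are then computable and of Gevrey class $3/2$, so as Fourier multipliers they have kernels which, with all derivatives, are $O(e^{-c|x|^{2/3}})$.

Let $X=k\Omega$, $\Gamma=\partial X$ and $t(x)=\operatorname{dist}(x,\Gamma)$. Functions on $X$ are extended by zero, and we keep the name $\phi_j$ for the rescaled, normalized modes. Let $H$ be the Dirichlet realization of $-\Delta$ on $\RR^d\setminus\Gamma$, and $H_X$ its interior summand. We put
\[
\cH=k(H_X-1),\qquad P=1_{[-7,7]}(\cH).
\]
The eigenvalues of $\cH$ are $\mu_j=(k_j^2-k^2)/k$, and those we seek lie in $[0,3]$.

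With a small constant $a>0$, fixed in Appendix~\ref{a:local}, define
\begin{equation}\label{e:omega}
\omega(x)=e^{-a\sqrt{1+t(x)}},\qquad\text{so that}\quad \omega(x)/\omega(y)\le e^{a|x-y|^{1/2}}.
\end{equation}
We also write $\omega$ for multiplication by this function on $L^2(\RR^d)$ or $\ell^2(\ZZ^d)$. By Schur's test, an operator with kernel $O(e^{-c|x-y|^{2/3}})$ stays uniformly bounded when conjugated by $\omega^{\pm1}$.

The \emph{layer} $\Lambda\subset\ZZ^d$ is a set containing all lattice points with $t\le\log^3k$ and none with $t>2\log^3k$. Let $\Pi$ be the projection onto $\ell^2(\Lambda)$; then $\|(1-\Pi)\omega\|$ is negligible. Since $\partial\Omega$ is a compact smooth hypersurface, for a cube $I$ of side $w$ and $1\le r\le w$,
\begin{equation}\label{e:cover}
\Lambda\cap I\ \text{ meets }\ O\big((w/r)^{d-1}\log^3k\big)\ \text{ cubes of a grid of side } r.
\end{equation}
In particular $|\Lambda|=O(N\log^3k)$.

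\subsection{Fast operators}
A \emph{circuit} is a list of instructions $y\leftarrow cx+c'x'$, starting from the entries of an input vector. It is \emph{stable} if a power of $k$ bounds its coefficients, the linear maps from the input to each intermediate value, and the linear maps from each intermediate value to the output. A stable circuit of polynomial length can be run on unit vectors with error $k^{-A}$ using numbers of $O(\log k)$ bits.

\begin{defn}
An operator $L=L(k)$ on $\ell^2(\ZZ^d)$ is \emph{fast} if
\begin{enumerate}
\item[(i)] $\|L\|\le k^{O(1)}$ and $\|L-\Pi L\Pi\|$ is negligible;
\item[(ii)] for all $A,\eps>0$ one can construct, in $O(N^{1+\eps})$ bit operations, a stable circuit whose matrix is within $k^{-A}$ of $\Pi L\Pi$.
\end{enumerate}
We use the same word for block matrices with $(\log k)^{O(1)}$ uniformly fast blocks.
\end{defn}

Sums and products of fast operators are fast. So are adjoints, by reversing the circuit. An iteration $x\leftarrow Lx+y$ with $\|L\|\le1$ and polynomially many steps is stable if $L$ is implemented by a sufficiently accurate stable circuit, because the errors from different steps merely add. In particular, suppose that $L-1$ is fast, $\|L\|\le C$ and $\|L^{-1}\|\le\kappa\le k^{O(1)}$. Then $O(\kappa^2\log k)$ terms of
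\begin{equation}\label{e:rich}
L^{-1}=C^{-2}\sum_{j\ge0}(1-C^{-2}L^*L)^jL^*
\end{equation}
give a stable circuit for $L^{-1}$.

\subsection{The lattice equation}
Fix a real even cutoff $b(\xi)$, equal to $\sqrt2$ for $|\xi|\le2$ and supported in $|\xi|\le3$. For $p\in\ZZ^d$ let $b_p(x)=(2\pi)^{-d}\int e^{i(x-p)\cdot\xi}b(\xi)\,d\xi$, and define $\bb:\ell^2(\ZZ^d)\to L^2(\RR^d)$ by $\bb c=\sum c_pb_p$. Since $3<\pi$, the sampling theorem gives $\bb\bb^*=b(D)^2$. We observe functions on $X$ through the map
\[
\Phi:L^2(X)\to\ell^2(\ZZ^d),\qquad \Phi u=\omega\,\bb^*u .
\]

For $|z-1|\le\frac12$ the form of $-\Delta+b(D)^2-z$ is uniformly coercive on $H^1(\RR^d)$. Let $R_0$ and $R_1$ be its inverses on $H^1(\RR^d)$ and $H^1_0(\RR^d\setminus\Gamma)$ respectively, and put
\[
K_0=\bb^*R_0\bb,\qquad K_1=\bb^*R_1\bb,\qquad K_X=\bb^*1_XR_1\bb .
\]
These problems have no propagating waves, so they can be solved locally. The following is proved in Appendix~\ref{a:local}.

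\begin{lemma}\label{l:local}
Uniformly for $|z-1|\le\frac12$:
\begin{enumerate}
\item[(i)] $\|\omega R_1f\|\le C\|\omega f\|$ for $f\in L^2(\RR^d)$.
\item[(ii)] $T:=\omega^{-1}(K_0-K_1)\omega^{-1}$ is bounded and fast.
\item[(iii)] $\omega K_X\omega^{-1}$ is bounded, and $\Pi\omega K_X\omega^{-1}\Pi$ is fast.
\item[(iv)] For $y\in\Gamma$ and $u\in\Ran P$,
\[
\partial_\nu u(y)=\sum_p c_y(p)(\Phi u)_p+O(\|(H_X-z)u\|),\qquad |c_y(p)|\le Ce^{-a|y-p|^{1/2}} .
\]
Each $c_y(p)$ can be computed to within $k^{-A}$ in $O(k^\eps)$ bit operations.
\end{enumerate}
\end{lemma}

Now let
\begin{equation}\label{e:z}
z=1+\zeta/k,\qquad |\zeta|\le20,\quad 1/k\le\Im\zeta\le1,
\end{equation}
and set
\[
G_0=1+\bb^*(-\Delta-z)^{-1}\bb,\qquad G_1=1+\bb^*(H-z)^{-1}\bb,\qquad W_i=\omega G_i\omega .
\]
The operator $G_0$ is the lattice Fourier multiplier $1+b(\xi)^2/(|\xi|^2-z)$, $\xi\in[-\pi,\pi]^d$, whose imaginary part is nonnegative. The resolvent identity gives $(H-z)^{-1}\bb=R_1\bb G_1$ and $G_i=(1-K_i)^{-1}$. Hence $G_1^{-1}-G_0^{-1}=\omega T\omega$, and
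\begin{equation}\label{e:LS}
W_0-W_1=W_0TW_1=W_1TW_0 .
\end{equation}
Since $1_X$ commutes with $(H-z)^{-1}$, we also have
\begin{equation}\label{e:interior}
\Phi(H_X-z)^{-1}\Phi^*=\omega\bb^*1_X(H-z)^{-1}\bb\,\omega=(\omega K_X\omega^{-1})W_1 .
\end{equation}
What we need about $G_0$ is proved in Appendix~\ref{a:sum}.

\begin{lemma}\label{l:sum}
Let $\chi$ be a fixed cutoff on the frequency torus, possibly $\chi\equiv1$, and let $g$ be the convolution kernel of $\chi(D)G_0$. Uniformly for $z$ as in \eqref{e:z}:
\begin{enumerate}
\item[(i)] If $\chi$ vanishes near the unit sphere, then $g$ is rapidly decreasing. If $\xi\cdot e\ge2c|\xi|$ on $\operatorname{supp}\chi$, where $e$ is a unit vector and $c>0$, then $g$ is rapidly decreasing in the region $x\cdot e\le c|x|$.
\item[(ii)] For a cube $I$ of side $1\le w\le Ck$, one can construct in $O(w^{d-1}k^\eps)$ bit operations a stable circuit within $k^{-A}$ of the matrix $(g(p-q))_{p,q\in\Lambda\cap I}$. In particular $\omega\chi(D)G_0\omega$ is fast.
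\end{enumerate}
\end{lemma}

\section{Estimates in the layer}\label{s:est}

Let $u\in H^2\cap H^1_0$ on one side of $\Gamma$, let $\lambda\in[\frac12,\frac32]$, and put $f=(-\Delta-\lambda)u$. For a smooth real function $\psi$ with bounded derivatives, integration by parts gives the Rellich--Morawetz identity
\begin{multline}\label{e:mor}
\Re\int\bar f\,(2\nabla\psi\cdot\nabla u+u\Delta\psi)\\
=\int\Big(2\psi''(\nabla u,\nabla\bar u)-\tfrac12|u|^2\Delta^2\psi\Big)-\int_\Gamma\partial_\nu\psi\,|\partial_\nu u|^2 ,
\end{multline}
where $\nu$ points out of the side considered. Note that $\|u\|_{H^1}\le C(\|u\|+\|f\|)$.

\begin{lemma}\label{l:upper}
For $u$ in the domain of $H$ and $f=(H-\lambda)u$,
\[
\|\omega u\|^2\le C\big(k^{-1}\|u\|^2+\|f\|\,\|u\|+\|f\|^2\big).
\]
\end{lemma}

\begin{proof}
We treat each side of $\Gamma$ separately. In a collar $t<ck$ the function $t$ is smooth, and its derivatives of order two and higher are $O(1/k)$. Let $\chi=\chi(t/k)$ be a cutoff with values in $[0,1]$, supported in the collar and equal to $1$ for $t\le ck/2$. Take $\psi$ to be a function of $t$ with $d\psi/dt=\chi\,t/(1+t)$. The boundary term in \eqref{e:mor} vanishes, and
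\[
\psi''=\frac{\chi}{(1+t)^2}\nabla t\otimes\nabla t+O(1/k),\qquad
\Delta^2\psi=\frac{6\chi}{(1+t)^4}+O(1/k).
\]
Put $I_1=\int\chi(1+t)^{-2}|\partial_tu|^2$ and $I_0=\int\chi(1+t)^{-4}|u|^2$. Then
\[
2I_1-3I_0\le C\|f\|\,\|u\|_{H^1}+Ck^{-1}\|u\|_{H^1}^2 .
\]
We also have a Hardy inequality. Expanding the square below and integrating the cross term by parts, using $u|_\Gamma=0$, gives
\[
0\le\int\frac{\chi}{(1+t)^2}\Big|\partial_tu-\frac{3u}{2(1+t)}\Big|^2=I_1-\tfrac94I_0+O(k^{-1}\|u\|^2).
\]
Thus $2I_1-3I_0\ge\frac32I_0-Ck^{-1}\|u\|^2$. Finally, $\omega^2\le C\chi(1+t)^{-4}+C/k$.
\end{proof}

\begin{proposition}\label{p:res}
For $z$ as in \eqref{e:z}, $\|W_1\|\le C(\log k+1/\Im\zeta)$.
\end{proposition}

\begin{proof}
Let $E_s$ be the spectral projector of $H$ for $[\Re z-s,\Re z+s]$. Lemma~\ref{l:upper} gives $\|\omega E_s\|^2\le Cs$ for $1/k\le s\le2$. Decompose $(H-z)^{-1}$ dyadically according to the distance from $\Re z$. The innermost piece contributes at most $C/\Im\zeta$ to $\|\omega(H-z)^{-1}\omega\|$. Each of the next $O(\log k)$ pieces contributes at most $C$, as does the part at distance greater than $1$. To finish, use the boundedness of $\omega\bb^*\omega^{-1}$.
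\end{proof}

\begin{proposition}\label{p:frame}
There are $c_0,c,C>0$ such that, if $u\in L^2(X)$ has $\cH$-spectral support in a subinterval of $[-10,10]$ of length $c_0$, then
\[
c\|u\|^2\le k\|\Phi u\|^2\le C\|u\|^2 .
\]
\end{proposition}

\begin{proof}
For a suitable $\lambda$, the function $f=(H_X-\lambda)u$ satisfies $\|f\|\le c_0\|u\|/k$. The upper bound follows from $\|\Phi u\|\le C\|\omega u\|$ and Lemma~\ref{l:upper}.

For the lower bound use \eqref{e:mor} on $X$ with $\psi=|x|^2/2$. Since $|x|\le Ck$ there and $\|\nabla u\|^2=\lambda\|u\|^2+\langle f,u\rangle$, we get
\[
\|u\|^2\le Ck\|\partial_\nu u\|_{L^2(\Gamma)}^2+Cc_0\|u\|^2 .
\]
Elliptic regularity on unit balls gives $\|\partial_\nu u\|_{L^2(\Gamma)}\le C(\|\omega u\|+\|f\|)$. Also $u=R_1(\bb\bb^*u+f)$, with $R_1$ taken at $z=\lambda$, so Lemma~\ref{l:local}(i) gives $\|\omega u\|\le C(\|\Phi u\|+\|f\|)$. Combine the three inequalities and take $c_0$ small.
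\end{proof}

Only the size of $x\cdot\nu$ was used, not its sign. This is why $\Omega$ need not be star-shaped.

\section{Directional sweeps and the resolvent}\label{s:sweep}

Our aim is to solve \eqref{e:LS} for $W_1$. The solution is of moderate size by Proposition~\ref{p:res}, but $W_0$ is large on waves travelling along the layer. We first treat the problem in which the boundary is replaced by an absorbing layer. Put
\[
B=-iW_0,\qquad Z=(1+B)^{-1}.
\]
Since $\Re B\ge0$, we have $\|Z\|\le1$. All statements in this section are uniform for $z$ as in \eqref{e:z}.

\subsection{A single sweep}
Let the index $e$ run over $0$ and the $2d$ signed coordinate vectors. Choose a partition of unity $\sum_e\chi_e=1$ on the frequency torus, and cutoffs $\tilde\chi_e\ge0$ with $\tilde\chi_e\chi_e=\chi_e$. We require that $\tilde\chi_0$ vanish near the unit sphere, and that
\[
\operatorname{supp}\tilde\chi_e\subset\Big\{\tfrac12<|\xi|<\tfrac32,\ \ \xi\cdot e>\frac{|\xi|}{2\sqrt d}\Big\}\qquad(e\ne0).
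\]
Define
\[
S_e=\omega^{-1}\tilde\chi_e(D)\,\omega,\qquad B_e=BS_e=-i\,\omega\,\tilde\chi_e(D)G_0\,\omega .
\]
Then $S_e$ is bounded, $B_e$ is fast, and $\Re B_e\ge0$. Let $B_e^+$ be the matrix that keeps the entries $B_e(p,q)$ with $(p-q)\cdot e>0$ and is zero elsewhere; thus $B_0^+=0$. Lemma~\ref{l:sum}(i) gives $\|B_e-B_e^+\|\le C_1$. We set
\[
D_e=C_1+1+B_e^+ .
\]
This matrix is triangular when the lattice is ordered by $p\cdot e$, and
\begin{equation}\label{e:De}
\Re D_e\ge1,\qquad \|D_e^{-1}\|\le1,\qquad \|D_e-B_e\|\le2C_1+1 .
\end{equation}

\begin{lemma}\label{l:onesweep}
$D_e^{-1}$ is the sum of a scalar and a fast operator.
\end{lemma}

\begin{proof}
Let $e\neq 0$. Because of the factors $\omega$, replacing $B_e^+$ by $\Pi B_e^+\Pi$ makes a negligible change. So it is enough to solve the triangular system on $\Lambda$. We use recursive forward substitution, as for Volterra equations \cite{HLS}. Consider a slab in which $p\cdot e$ ranges over a dyadic interval of length $w$. Solve on the first half, subtract its contribution from the right-hand side in the second half, and solve on the second half. When $w=1$ the matrix is scalar.

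Fix $\delta>0$. By Lemma~\ref{l:sum}(i), the entries coupling the two halves are negligible unless $|p-q|\le C\max(w,k^\delta)$. For $w<k^\delta$ we apply Lemma~\ref{l:sum}(ii) on a cube of side $Ck^\delta$ about each source point, at total cost $Nk^{O(\delta)}$. For $w\ge k^\delta$ we divide the slab into cubes of side $w$, and treat the sources in each by Lemma~\ref{l:sum}(ii) on the concentric cube of side $Cw$. By \eqref{e:cover}, all the slabs of thickness $w$ together contain $O((k/w)^{d-1}\log^3k)$ cubes that meet $\Lambda$. Each of the $O(\log k)$ levels thus costs $Nk^{O(\delta)}$.

Each off-diagonal entry is used at just one level. The circuit therefore solves exactly a triangular system whose matrix is within $k^{-A}$ of $\Pi D_e\Pi$, with $A$ as large as we wish. An error made inside one of the summations acts as a perturbation of the right-hand side. Accuracy and stability now follow from \eqref{e:De}.
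\end{proof}

\subsection{Combining the sweeps}

\begin{proposition}\label{p:Z}
The operator $Z-1$ is fast.
\end{proposition}

\begin{proof}
Let $V_e=(1+B)S_eD_e^{-1}=(S_e+B_e)D_e^{-1}$. These operators are uniformly bounded, by \eqref{e:De}. We claim that
\begin{equation}\label{e:V}
c\le\mathcal V:=\sum_eV_eV_e^*\le C .
\end{equation}
Given $y$, let $x=Zy$, so that $\|x\|\le\|y\|$ and $\|Bx\|\le2\|y\|$. Put $x_e=\omega^{-1}\chi_e(D)\omega x$. Then $\sum x_e=x$, $S_ex_e=x_e$ and $\|x_e\|\le C\|y\|$. As $\chi_e(D)$ commutes with $G_0$,
\[
B_ex_e=-i\,\omega\,\chi_e(D)G_0\,\omega x=\big(\omega\chi_e(D)\omega^{-1}\big)Bx .
\]
So $\|B_ex_e\|\le C\|y\|$ too, and $y_e:=D_ex_e$ satisfies $\|y_e\|\le C\|y\|$. Now $\sum V_ey_e=(1+B)x=y$. Hence
\[
\|y\|^2=\sum_e\langle y_e,V_e^*y\rangle\le C\|y\|\,\langle\mathcal Vy,y\rangle^{1/2},
\]
which proves \eqref{e:V}.

By the definition of $V_e$,
\[
Z=\sum_eS_eD_e^{-1}V_e^*\,\mathcal V^{-1},
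\]
and $O(\log k)$ terms of the series $\mathcal V^{-1}=C^{-1}\sum_j(1-\mathcal V/C)^j$ suffice. With negligible error, $S_e$ may be restricted to the band $|p-q|\le\log^3k$ and applied directly. The other factors are scalars plus fast operators. If the input is supported in $\Lambda$, all iterates are supported in $\{t\le C\log^4k\}$, which has $O(N\log^4k)$ lattice points. This gives the circuit. Finally $Z-1=-BZ=-ZB$ is negligibly close to $\Pi(Z-1)\Pi$.
\end{proof}

\subsection{Functions of the Dirichlet Laplacian}

\begin{proposition}\label{p:calc}
Let $g=g_k$ be supported in $[-10,10]$, with computable derivatives satisfying $|g^{(j)}|\le C_j(\log k)^{3j}$. Then $\Phi g(\cH)\Phi^*$ is fast.
\end{proposition}

\begin{proof}
Consider
\[
F=(1+TW_0)Z=Z+iT(1-Z).
\]
It is bounded, and $F-1$ is fast by Lemma~\ref{l:local}(ii) and Proposition~\ref{p:Z}. By \eqref{e:LS}, the inverse of $1+TW_0$ is $1-TW_1$, and $W_0(1-TW_1)=W_1$. Therefore
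\[
F^{-1}=1-TW_1-iW_1,\qquad W_1=i(1-Z)F^{-1}.
\]
Proposition~\ref{p:res} gives $\|F^{-1}\|\le C(\log k+1/\Im\zeta)$. By \eqref{e:rich}, \eqref{e:interior} and Lemma~\ref{l:local}(iii), we obtain a stable circuit for
\[
\Phi(\cH-\zeta)^{-1}\Phi^*=k^{-1}\Phi(H_X-z)^{-1}\Phi^*
\]
at cost $O(N^{1+\eps}|\Im\zeta|^{-2})$. Taking adjoints covers the lower half plane.

It remains to approximate $g$ by a short sum of resolvents. We use the Helffer--Sj\"ostrand formula. Let $\tilde g(x+iy)=\chi(y)\sum_{j\le s}g^{(j)}(x)(iy)^j/j!$, where $\chi\in C_c^\infty(-1,1)$ equals $1$ near $0$. Then $|\bar\partial\tilde g|\le|y|^s(\log k)^{O(1)}$, and
\[
g(\mu)=\frac1\pi\int\frac{\bar\partial\tilde g(\zeta)}{\mu-\zeta}\,dx\,dy\qquad(\mu\in\RR,\ \zeta=x+iy).
\]
Multiply the integrand by a smooth cutoff that vanishes for $|y|\le k^{-\delta}$ and equals $1$ for $|y|\ge2k^{-\delta}$. This changes the integral by $k^{-\delta s}(\log k)^{O(1)}$. The new integrand has derivatives of order $j$ bounded by $k^{\delta(j+1)}(\log k)^{O(1)}$, uniformly in $\mu$. The trapezoid rule with spacing $k^{-2\delta}$ therefore has negligible error. It uses $O(k^{4\delta})$ points, all with $|\Im\zeta|\ge k^{-\delta}$. Choose $\delta$ small and then $s$ large.
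\end{proof}

\section{Exact linearization of the spectral flow}\label{s:unitary}

We now prove Theorem~\ref{t:unitary}. The main step is to correct $\Phi$ to an isometry on $\Ran P$, using only the operators of Proposition~\ref{p:calc}.

Choose a real $\theta\in C_c^\infty(-1,1)$ with $\sum_{l\in\ZZ}\theta(s-l)^2=1$. Let $J=\lceil\log^3k\rceil$ and $\theta_l(\mu)=\theta(J\mu-l)$ for $|l|\le9J$. Define
\[
\Psi u=\big(\sqrt k\,\Phi\theta_l(\cH)u\big)_{|l|\le9J},\qquad Q=\Psi^*\Psi,\qquad \Theta=\sum_l\theta_l(\cH)^2 .
\]
Proposition~\ref{p:frame} gives $c\Theta\le Q\le C\Theta$, where we may assume $c\le1\le C$. So $Q'=Q+1-\Theta$ satisfies $c\le Q'\le C$. The operators $Q$ and $Q'$ agree on functions with spectral support in $[-9,9]$. Moreover $Q=k\sum\theta_l(\cH)\Phi^*\Phi\theta_l(\cH)$ enlarges spectral supports by at most $2/J$.

Let $\rho$ be the Taylor polynomial of $s^{-1/2}$ at $s=C$, of degree $\lceil\log^2k\rceil$. Then $s\rho(s)^2-1$ is negligible on $[c,C]$. As this degree is $o(J)$, the powers of $Q$ occurring in $Q\rho(Q)^2$ cannot move spectral support from $[-7,7]$ out of $[-9,9]$. Hence
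\[
Q\rho(Q)^2P=Q'\rho(Q')^2P=P+\text{negligible}.
\]
Thus $\Psi\rho(Q)P=\rho(\Psi\Psi^*)\Psi P$ is isometric on $\Ran P$ up to a negligible error. Applying $\Pi$ in each block changes it negligibly. Taking the polar part, we obtain an exact isometry
\begin{equation}\label{e:U}
U:\Ran P\to\CC^n,\qquad U=\rho(\Psi\Psi^*)\Psi P+\text{negligible},
\end{equation}
where $n=(18J+1)|\Lambda|=O(N\log^6k)$.

Fix a smooth nondecreasing function $\vartheta$, equal to $0$ on $(-\infty,-2]$, to $1+\mu/3$ on $[-1,4]$, and to $2\pi$ on $[5,\infty)$. Put $g=e^{i\vartheta}-1$ and
\begin{equation}\label{e:M}
M=1+Ug(\cH)U^* .
\end{equation}
Then $MU\phi_j=e^{i\vartheta(\mu_j)}U\phi_j$ for $|\mu_j|\le7$, and $M$ is the identity on $(\Ran U)^\perp$. So $M$ is unitary and has the eigenphases \eqref{e:phase}. By \eqref{e:U},
\[
M-1=\rho(\Psi\Psi^*)\,\big(\Psi g(\cH)\Psi^*\big)\,\rho(\Psi\Psi^*)+\text{negligible}.
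\]
The blocks of $\Psi\Psi^*$ and $\Psi g(\cH)\Psi^*$ are $k\Phi(\theta_l\theta_{l'})(\cH)\Phi^*$ and $k\Phi(\theta_lg\theta_{l'})(\cH)\Phi^*$. They are fast by Proposition~\ref{p:calc}. Also $\rho(\Psi\Psi^*)$ is a polynomial with bounded coefficients in the contraction $1-\Psi\Psi^*/C$, so Horner's rule applies it stably. Hence $M-1$ is fast, and Theorem~\ref{t:unitary} is proved. \qed

\begin{remark}
In \cite{BH} the weight $(x\cdot\nu)^{-1}$ makes all eigenvalues of the NtD map cross zero at a known speed, by Rellich's identity. The eigenfrequencies are then estimated by extrapolation. Here $\rho(\Psi\Psi^*)$ takes over the normalizing role of that weight, and $M$ replaces the Cayley transform of the NtD map. The flow \eqref{e:phase} of its eigenphases with $k$ is known exactly, so there is no extrapolation error.
\end{remark}

\section{Extraction of eigenfrequencies and eigenmodes}\label{s:extract}

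We work to an accuracy $\tau=k^{-A'}$, with $A'$ chosen last. A quantity is \emph{small} if it is $O(\tau k^C)$ with an exponent $C$ independent of $A'$. The eigenphases we seek lie in $[1,2]$. Let $\mathcal I=[\frac56,\frac{13}6]$.

\subsection{Reconstructing boundary data}

\begin{lemma}\label{l:recon}
Suppose we are given vectors $v_1,\dots,v_r\in\CC^n$, orthonormal up to small errors, and numbers $\hat\alpha_i\in\mathcal I$ with $(M-e^{i\hat\alpha_i})v_i$ small. Suppose that $U\phi_j$ is at small distance from their span for each $j\in\mathcal J$. Then, for large $A'$, the eigenpairs $j\in\mathcal J$ can be computed in $O(rN^{1+\eps})$ bit operations.
\end{lemma}

\begin{proof}
Let $\hat\mu_i=3(\hat\alpha_i-1)\in[-\frac12,\frac72]$ and $\hat k_i^2=k^2+k\hat\mu_i$. Choose $\chi\in C_c^\infty(-7,7)$ equal to $1$ on $[-1,4]$, and put $u_i'=\chi(\cH)U^*v_i$. We have $|1-e^{i\hat\alpha_i}|\ge c$, and $|e^{i\vartheta(\mu)}-e^{i\hat\alpha_i}|\ge c|\mu-\hat\mu_i|$ for $|\mu|\le7$. By \eqref{e:M}, both $v_i-Uu_i'$ and $(\cH-\hat\mu_i)u_i'$ are small.

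Multiplying the family $(u_i')$ by the inverse square root of its Gram matrix gives orthonormal $u_i\in\Ran P$ with $u_i-u_i'$ small. This step belongs only to the analysis. After scaling back to $\Omega$, which costs a fixed power of $k$, the $u_i$ satisfy (i) and (iii) of Definition~\ref{d:compute}.

By \eqref{e:U}, $\Phi u_i$ differs by a small error from $\Phi\chi(\cH)\Psi^*\rho(\Psi\Psi^*)v_i$, which we can compute by Proposition~\ref{p:calc}.Lemma~\ref{l:local}(iv), with $z=1+\hat\mu_i/k$, then gives $\partial_\nu u_i$ with small error, at a cost per node that is an arbitrarily small power of $k$.
\end{proof}

\subsection{The finite precision algorithm}
We prove Theorem~\ref{t:main}(b). By \eqref{e:phase}, condition \eqref{e:sparse} implies that at most $m$ eigenphases lie within $\eta/2N$ of $\alpha_j$. Let $\ell$ be the least power of two for which $h=2\pi/\ell$ satisfies $(2m+3)h\le\eta/2N$. Thus $\ell=O(mN/\eta)$. Take a smooth nonnegative partition of unity on the circle of the form $g_l(\alpha)=g(\alpha/h-l)$, $l\in\ZZ/\ell\ZZ$, with $\operatorname{supp}g\subset(-1,1)$.

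\emph{Step 1: filtering.} Draw an $n\times(m+1)$ matrix $Y$ of independent standard complex Gaussians, and let $y$ be its first column. Rounding $Y$ is absorbed in the errors below. The Fourier series
\[
g_l(M)Y=\sum_s\hat g_0(s)\,e^{-ishl}M^sY
\]
may be cut off at $|s|\le\ell k^\delta$ with negligible error. Compute these powers successively. Their errors grow only linearly in $|s|$, since $M$ is unitary. One FFT of length $\ell$ for each matrix entry then gives $g_l(M)Y$ for all $l$ at once, with error less than $\tau/2$. The cost is $m\ell Nk^{O(\delta)}$.

There is a $C_0$, independent of $A'$, such that with probability at least $1-k^{-A}$:
\begin{itemize}
\item $\|Y\|\le k^{C_0}$, and $|\langle y,U\phi_j\rangle|\ge k^{-C_0}$ for all $\phi_j\in\Ran P$;
\item for every spectral projector $E\neq0$ of $M$ onto an arc, the first $\min(\operatorname{rank}E,m+1)$ singular values of $EY$ are at least $k^{-C_0}$.
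\end{itemize}
Indeed there are $O(n^2)$ such projectors, and in an orthonormal basis of $\Ran E$ the matrix $EY$ is standard Gaussian. An $s\times s$ Gaussian matrix has a singular value below $\sigma$ with probability at most $s^2\sigma^2$, because some column must then lie within $\sqrt s\,\sigma$ of the span of the others. Apply this to a maximal square submatrix.

\emph{Step 2: finding gaps.} Call an index $l$ with $hl\in\mathcal I$ \emph{empty} if the computed value of $\|g_l(M)y\|$ is at most $\tau$. If $\operatorname{supp}g_l$ contains no eigenphase, then $l$ is empty. If $l$ is empty, then $g_l\le2\tau k^{C_0}$ at every eigenphase. It follows that, for consecutive empty indices $l_1<l_2$, the sum $\sum_{l_1<l<l_2}g_l(M)$ differs by a small error from the spectral projector $E$ of the arc $(hl_1,hl_2)$. So we know $EY$ up to a small error. We discard arcs with $l_2=l_1+1$. Each remaining arc contains an eigenphase, so at most $n$ remain.

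\emph{Step 3: small eigenproblems.} For each remaining arc, compute the singular value decomposition of the approximation to $EY$. The threshold $k^{-C_0}/2$ reveals $\min(\operatorname{rank}E,m+1)$. If this equals $m+1$, discard the arc. Otherwise the leading singular vectors form an orthonormal basis of $\Ran E$, up to small errors. Diagonalize $\Re M$ in this basis. Since $|\sin\alpha|\ge c$ on $\mathcal I$, the resulting vectors have small residuals for $M$ itself. With standard stable dense algorithms \cite{Parlett}, all arcs together take $n^2m^2(\log k)^{O(1)}$ bit operations and $O(n)$ applications of $M$ and $M^*$.

Vectors from different arcs are orthogonal up to small errors. It remains to see that no required eigenphase was discarded. Suppose $\alpha_j\in[1,2]$ satisfies \eqref{e:sparse}. The $2m+1$ grid points nearest to $\alpha_j$ on either side have the supports of their $g_l$ within $\eta/2N$ of $\alpha_j$. An eigenphase belongs to at most two supports, so there is an empty index among these on each side. The arc containing $\alpha_j$ therefore has at most $m$ eigenphases, and is kept. Lemma~\ref{l:recon} completes the proof. \qed

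\begin{remark}
Steps 1 and 2 locate the spectrum without any assumption. Each nonempty index has an eigenphase within $h$ of it, and each eigenphase in $[1,2]$ is within $h$ of a nonempty index. So, for every smooth domain, $O(\eta^{-1}N^{2+\eps})$ bit operations determine the set of eigenfrequencies in the window to within $\eta/N$.
\end{remark}

\subsection{Arbitrary spectra in exact arithmetic}
We prove Theorem~\ref{t:main}(a). Let $\tilde M$ be the matrix of a circuit with $\|\tilde M-M\|\le\tau$. Draw $\gamma$ uniformly from $[0,2\pi]$, and a diagonal matrix $\mathsf D$ with independent entries uniform on $[0,\tau]$. Put
\[
L=\Re(e^{-i\gamma}\tilde M)+\mathsf D .
\]
This Hermitian matrix can be applied exactly in $Nk^{O(\delta)}$ operations.

We first check that its eigenvectors serve for $M$. For any two eigenphases $\alpha,\alpha'$ of $M$,
\[
|\cos(\alpha-\gamma)-\cos(\alpha'-\gamma)|=|e^{i\alpha}-e^{i\alpha'}|\,\Big|\sin\Big(\frac{\alpha+\alpha'}2-\gamma\Big)\Big| .
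\]
Outside an event of probability $k^{-A-1}$, all these sines are at least $k^{-C_0}$ in modulus, with $C_0$ independent of $A'$. A unit eigenvector $v$ of $L$ satisfies $\|(\Re(e^{-i\gamma}M)-\cos(\alpha-\gamma))v\|\le4\tau$ for some eigenphase $\alpha$. Hence $\|(M-e^{i\alpha})v\|\le4\tau k^{C_0}$.

To diagonalize $L$ we use Minami's estimate \cite{Minami}, in the form valid for any Hermitian background \cite{GV}. It says that the sum of a fixed Hermitian $n\times n$ matrix and a diagonal matrix with independent, identically distributed entries of density at most $1/\tau$ has two or more eigenvalues in an interval $I$ with probability at most $(\pi n|I|/\tau)^2$. Cover $[-2,2]$ by short overlapping intervals, and also draw a Gaussian vector $y$. We find an exponent $C_1$ such that, outside an event of probability $k^{-A-1}$, the eigenvalues of $L$ are $k^{-C_1}$-separated, $\|y\|\le k^{C_1}$, and $y$ has a component of size at least $k^{-C_1}$ along each eigenvector.

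In particular $y$ is cyclic, so $n$ Lanczos steps give a tridiagonal matrix similar to $L$ \cite{Parlett}. From it we obtain the characteristic polynomial $\sum_{s\le n}c_s\lambda^s$, $c_n=1$, in $O(n^2)$ operations. Sturm bisection gives approximations $\hat\lambda_i$ to all eigenvalues, with error $\tau k^{-3C_1}$, in $O(n^2\log k)$ operations. Next compute the vectors
\[
y_{n-1}=y,\qquad y_{s-1}=Ly_s+c_sy\quad(1\le s\le n-1),
\]
and let $y(\lambda)=\sum_{s<n}\lambda^sy_s$. By the Cayley--Hamilton theorem,
\[
y(\lambda)=\det(\lambda-L)\,(\lambda-L)^{-1}y,
\]
with the right-hand side extended by continuity at the eigenvalues. Therefore the normalized vector $v_i=y(\hat\lambda_i)/\|y(\hat\lambda_i)\|$ is within $O(\tau)$ of a unit eigenvector for the $i$th eigenvalue.

A polynomial of degree less than $n$ can be evaluated at $n$ points in $n(\log n)^{O(1)}$ arithmetic operations \cite[Ch.~10]{GG}. Doing this in each coordinate gives all the $v_i$ in $n^2(\log n)^{O(1)}$ operations. Compute $\hat\alpha_i=\arg\langle\tilde Mv_i,v_i\rangle$ to within $\tau$, and keep the $v_i$ with $\hat\alpha_i\in\mathcal I$. If $\alpha_j\in[1,2]$, then $U\phi_j$ has small inner product with each discarded vector, and so lies at small distance from the span of the others. Lemma~\ref{l:recon} completes the proof. \qed

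\section{Conclusions}\label{s:conc}

The Dirichlet eigenpairs of a smooth domain in a unit frequency window can be computed at a cost of $N^{1+\eps}$ each, compared with $N^2$ for the scaling and NtD methods. There is no restriction on the shape or topology of the domain, or on its billiard flow. The geometry entered only through the covering bound \eqref{e:cover}, the local problems, and the two uses of the identity \eqref{e:mor}.

The following questions remain.
\begin{itemize}
\item Can clusters of size $k^c$ be handled in $N^{2+\eps}$ \emph{bit} operations? The algorithm for Theorem~\ref{t:main}(a) is not numerically stable.
\item Does the method extend to domains with corners? One would need a version of Lemma~\ref{l:upper}, in which a loss of $k^{o(1)}$ is harmless, and graded meshes for the local problems.
\item What can be done for the Neumann problem? Its whispering gallery modes violate Lemma~\ref{l:upper}.
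\item At what frequency does an implementation overtake the dense methods?
\end{itemize}

\appendix

\section{Proof of Lemma~\ref{l:local}}\label{a:local}

\emph{Decay.} We use the argument of Combes and Thomas \cite{CT}. Let $\varphi$ be real and bounded, with
$|\varphi(x)-\varphi(y)|\le\min(|x-y|,|x-y|^{1/2})$. Multiplication by $e^{s\varphi}$ preserves both form domains. For $|s|\le1$, conjugating by it changes the form of $-\Delta+b(D)^2-z$ by $O(|s|)$ in the norm of forms on $H^1$. For $-\Delta$ this follows from $|\nabla\varphi|\le1$, and for $b(D)^2$ from Schur's test. Coercivity therefore persists for $|s|\le a_0$, with some $a_0>0$, and
\begin{equation}\label{e:CT}
\|e^{s\varphi}R_if\|_{H^1}\le C\|e^{s\varphi}f\|,\qquad i=0,1 .
\end{equation}
By truncation this also holds for $\varphi=\sqrt{1+t}$ and for $\varphi=\sqrt{1+|x-q|}$. We fix $a=a_0/8$. The first choice of $\varphi$ gives (i).

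The second choice shows that the $(p,q)$ entries of $K_0$, $K_1$ and $K_X$ are $O(e^{-a_0|p-q|^{1/2}})$. With \eqref{e:omega} this gives the bound in (iii).

The function $w_q:=R_1b_q$ is the Galerkin approximation to $R_0b_q$ from $H^1_0(\RR^d\setminus\Gamma)$. Comparing with $\min(t,1)R_0b_q$, C\'ea's lemma gives
\[
\|R_0b_q-w_q\|_{H^1}\le C\|R_0b_q\|_{H^1(\{t<1\})}\le Ce^{-a_0t(q)^{1/2}} .
\]
We now have two bounds for the entries of $K_0-K_1$. Taking their geometric mean and using \eqref{e:omega}, we obtain
\[
|T(p,q)|\le C\exp\big(-2a\,t(q)^{1/2}-2a|p-q|^{1/2}\big).
\]
So $T$ is bounded and $T-\Pi T\Pi$ is negligible.

On each side of $\Gamma$, the function $w_q$ solves the Dirichlet problem for
\[
(-\Delta-z)w_q=b_q-b(D)^2w_q .
\]
The operator $b(D)^2$ is smoothing, and $\Gamma$ is uniformly smooth at unit scale. By \eqref{e:CT} and local elliptic regularity,
\begin{equation}\label{e:wq}
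|\partial^\beta w_q(x)|\le C_\beta\,e^{-a_0|x-q|^{1/2}}\qquad(x\notin\Gamma).
\end{equation}
For (iv), let $f=(H_X-z)u$ and write
\[
u=\sum_p\omega(p)^{-1}(\Phi u)_p\,w_p+R_1f .
\]
Take $c_y(p)=\omega(p)^{-1}\partial_\nu w_p(y)$, with the derivative from inside $X$. Its bound follows from \eqref{e:wq}. Since $f\in\Ran P$, every Sobolev norm of $f$ on $X$ is $O(\|f\|)$. The same is then true of $R_1f$, so $\partial_\nu R_1f(y)=O(\|f\|)$.

\emph{Computation.} To accuracy $k^{-A}$, each column of the matrices in (ii) and (iii), and each vector $c_y$, has $(\log k)^{O(1)}$ significant entries. On these entries the factors involving $\omega$ are bounded by a power of $k$. So it is enough to compute each $w_q$, $q\in\Lambda$, and its one-sided first derivatives, to any algebraic accuracy in $k^{O(\delta)}$ bit operations. The function $R_0b_q$ is treated in the same way, without the boundary condition.

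Flatten $\Gamma$ near $q$ by a chart, and take a cube of side $\log^4k$ centred on the nearest boundary point. Use continuous piecewise polynomials of fixed degree $s$ on a grid of spacing about $k^{-\delta}$ aligned with $\Gamma$, vanishing on $\Gamma$ and on the boundary of the cube. By \eqref{e:wq}, cutting off $w_q$ smoothly inside the cube makes a negligible change. The interpolation error is $k^{-\delta s}(\log k)^{O(1)}$ in $H^1$ and in $W^{1,\infty}$. C\'ea's lemma gives the same bound for the Galerkin error in $H^1$. Inverse inequalities extend it to $W^{1,\infty}$, with a loss $k^{O(\delta)}$ \cite{Ciarlet}.

The Galerkin system has order $k^{O(\delta)}$ and, by coercivity, polynomially bounded condition number. Its entries, and the inner products with $b_p$ and $1_Xb_p$, are integrals of smooth functions over cells or pairs of cells. Gauss rules of fixed high order evaluate them to any algebraic accuracy. The kernels of $b(D)$ and $b(D)^2$ are evaluated by the trapezoid rule with $k^{O(\delta)}$ nodes. A stable dense solve costs $k^{O(\delta)}$. Choose $\delta$ small and then $s$ large. \qed

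\section{Proof of Lemma~\ref{l:sum}}\label{a:sum}

We need a sparse Fourier transform. The following is the butterfly algorithm of \cite{MB,Ying,KM}, with a large branching factor so that there are boundedly many levels.

\begin{lemma}\label{l:butterfly}
Let $1\le w\le Ck$, and let $\kappa$ be a power of two comparable to $k^\delta$. Let $I_0$ be a cube of side $w$. Let $\Xi\subset[-2,2]^d$ have $O(\kappa w^{d-1})$ points, and meet $O(\kappa r^{d-1})$ grid cubes of side $1/r$ for each $r\ge1$. Then a stable circuit within $k^{-A}$ of $(e^{-ip\cdot\xi})_{\xi\in\Xi,\,p\in\Lambda\cap I_0}$ can be constructed in $w^{d-1}k^{O(\delta)}$ bit operations.
\end{lemma}

\begin{proof}
Let $(c_p)$ be the input. For $r=1,\kappa,\kappa^2,\dots$, use nested grids of spatial cubes $I$ of side $r$, with centres $x_I$, and nested grids of frequency cubes $I^*$ of side $1/(\kappa r)$. Keep only cubes that meet $\Lambda\cap I_0$ or $\Xi$ respectively. Stop when one spatial cube contains $I_0$; this takes $O(1/\delta)$ levels.

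For each pair $(I,I^*)$ we store approximate values of
\[
F_I(\xi)=\sum_{p\in I}c_pe^{-i(p-x_I)\cdot\xi}
\]
at a tensor grid of $s^d$ Chebyshev nodes in $I^*$. Interpolation from the exact values has error $O(\kappa^{-s})\sum_{p\in I}|c_p|$ on $I^*$. At the first level the values are computed directly. If $I'$ is a cube at the next level, then
\[
F_{I'}(\xi)=\sum_{I\subset I'}e^{-i(x_I-x_{I'})\cdot\xi}F_I(\xi),
\]
and we evaluate this at the new nodes using the interpolants from the previous level. At the last level we interpolate to $\Xi$.

By \eqref{e:cover} there are $w^{d-1}k^{O(\delta)}$ pairs at each level, and each costs $k^{O(\delta)}$. Relative to $\sum|c_p|$, errors are multiplied at each level by the Lebesgue constant, which does not depend on $k$. The circuit is thus stable, with error $O(\kappa^{-s})\sum|c_p|$. Take $s$ large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:sum}]
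Let $\psi$ be the product of $\chi b^2$ with a cutoff that equals $1$ near the unit sphere and is supported in $\frac12<|\xi|<\frac32$. The multiplier $\chi G_0$ differs from $\psi/(|\xi|^2-z)$ by a uniformly smooth function on the torus, whose kernel is rapidly decreasing. The kernel of $\psi/(|\xi|^2-z)$ is
\begin{equation}\label{e:time}
i\int_0^\infty e^{isz}E(s,x)\,ds,\qquad E(s,x)=(2\pi)^{-d}\int e^{i(x\cdot\xi-s|\xi|^2)}\psi(\xi)\,d\xi .
\end{equation}
Here $|e^{isz}|\le1$, and the phase has gradient $x-2s\xi$. By nonstationary phase, $E$ decreases rapidly in $1+s+|x|$ outside the region $s/2\le|x|\le4s$.

Under the cone hypothesis in (i), $E$ also decreases rapidly where $x\cdot e\le c|x|$, because the angle between $x$ and $\xi$ is then bounded below. If instead $\chi$ vanishes near the sphere, the whole multiplier is uniformly smooth. This proves (i).

For (ii), insert in \eqref{e:time} a dyadic partition of unity $\sum_\sigma\beta(s/\sigma)$, with $\operatorname{supp}\beta\subset(\frac12,2)$ and $\sigma$ a power of two. The smooth part and the terms with $\sigma\le k^\delta$ together have a kernel that is negligible for $|x|>k^{2\delta}$. We compute it by quadrature and sum directly, at cost $k^{O(\delta)}$ per point. The terms with $\sigma>\max(Cw,k^\delta)$ have negligible sum on $I-I$.

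There remain $O(\log k)$ terms, with $k^\delta<\sigma\le Cw$. The kernel $g_\sigma$ of such a term decreases rapidly in $\sigma+|x|$ for $|x|>8\sigma$. Its multiplier is
\[
m_\sigma(\xi)=i\sigma\,\psi(\xi)\,\hat\beta\big(\sigma(|\xi|^2-z)\big).
\]
Since $\sigma|z-1|\le C$, this is negligible outside the shell $\big||\xi|-1\big|\le k^\delta/\sigma$.

Cover $I$ by grid cubes of side $\sigma$. Each interacts with boundedly many others. For $p,q$ in an interacting pair of cubes and a large constant $C'$, Poisson summation gives
\[
g_\sigma(p-q)=(C'\sigma)^{-d}\sum_{\xi\in\Xi}m_\sigma(\xi)\,e^{ip\cdot\xi}e^{-iq\cdot\xi}+\text{negligible},
\]
where $\Xi$ consists of the points of $(2\pi/C'\sigma)\ZZ^d$ in the shell. Each coefficient costs $k^{O(\delta)}$ to compute. The set $\Xi$ satisfies the hypotheses of Lemma~\ref{l:butterfly} with $w$ replaced by $\sigma$. One application of that circuit and one of its adjoint handle the pair, at cost $\sigma^{d-1}k^{O(\delta)}$. By \eqref{e:cover} there are $O((w/\sigma)^{d-1}\log^3k)$ pairs meeting $\Lambda$. The total cost is $w^{d-1}k^{O(\delta)}$.
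\end{proof}

\begin{thebibliography}{99}

\bibitem{BH11} A.~H. Barnett and A.~Hassell, Boundary quasi-orthogonality and sharp inclusion bounds for large Dirichlet eigenvalues, \emph{SIAM J. Numer. Anal.} 49 (2011), 1046--1063.

\bibitem{BH} A.~H. Barnett and A.~Hassell, Fast computation of high-frequency Dirichlet eigenmodes via spectral flow of the interior Neumann-to-Dirichlet map, \emph{Comm. Pure Appl. Math.} 67 (2014), 351--407.

\bibitem{BT} T.~Betcke and L.~N. Trefethen, Reviving the method of particular solutions, \emph{SIAM Rev.} 47 (2005), 469--491.

\bibitem{Beyn} W.-J. Beyn, An integral method for solving nonlinear eigenvalue problems, \emph{Linear Algebra Appl.} 436 (2012), 3839--3863.

\bibitem{Bog} E.~B. Bogomolny, Semiclassical quantization of multidimensional systems, \emph{Nonlinearity} 5 (1992), 805--866.

\bibitem{Ciarlet} P.~G. Ciarlet, \emph{The Finite Element Method for Elliptic Problems}, North-Holland, 1978.

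\bibitem{CT} J.~M. Combes and L.~Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, \emph{Comm. Math. Phys.} 34 (1973), 251--270.

\bibitem{EY} B.~Engquist and L.~Ying, Sweeping preconditioner for the Helmholtz equation: hierarchical matrix representation, \emph{Comm. Pure Appl. Math.} 64 (2011), 697--735.

\bibitem{GMS} J.~Galkowski, E.~H. M\"uller and E.~A. Spence, Wavenumber-explicit analysis for the Helmholtz $h$-BEM: error estimates and iteration counts for the Dirichlet problem, \emph{Numer. Math.} 142 (2019), 329--357.

\bibitem{GG} J.~von zur Gathen and J.~Gerhard, \emph{Modern Computer Algebra}, 3rd ed., Cambridge University Press, 2013.

\bibitem{GV} G.~M. Graf and A.~Vaghi, A remark on the estimate of a determinant by Minami, \emph{Lett. Math. Phys.} 79 (2007), 17--22.

\bibitem{HLS} E.~Hairer, C.~Lubich and M.~Schlichte, Fast numerical solution of nonlinear Volterra convolution equations, \emph{SIAM J. Sci. Statist. Comput.} 6 (1985), 532--541.

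\bibitem{HT} A.~Hassell and T.~Tao, Upper and lower bounds for normal derivatives of Dirichlet eigenfunctions, \emph{Math. Res. Lett.} 9 (2002), 289--305.

\bibitem{KB} D.~A. Kapp and G.~S. Brown, A new numerical method for rough-surface scattering calculations, \emph{IEEE Trans. Antennas Propag.} 44 (1996), 711--721.

\bibitem{KM} S.~Kunis and I.~Melzer, A stable and accurate butterfly sparse Fourier transform, \emph{SIAM J. Numer. Anal.} 50 (2012), 1777--1800.

\bibitem{MGSS} P.~Marchand, J.~Galkowski, A.~Spence and E.~A. Spence, Applying GMRES to the Helmholtz equation with strong trapping: how does the number of iterations depend on the frequency?, arXiv:2102.05367.

\bibitem{MB} E.~Michielssen and A.~Boag, A multilevel matrix decomposition algorithm for analyzing scattering from large structures, \emph{IEEE Trans. Antennas Propag.} 44 (1996), 1086--1093.

\bibitem{Minami} N.~Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model, \emph{Comm. Math. Phys.} 177 (1996), 709--725.

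\bibitem{Nigam} N.~Nigam, At the intersection of numerical analysis and spectral geometry, arXiv:2512.25012.

\bibitem{OL} M.~Orel and \v{C}.~Lozej, QuantumBilliards.jl: an extensible, user friendly, high-performance Julia library for the large scale computation of spectra and eigenstates of quantum billiards and related problems, arXiv:2610.32605.

\bibitem{Parlett} B.~N. Parlett, \emph{The Symmetric Eigenvalue Problem}, SIAM, 1998.

\bibitem{Rokhlin} V.~Rokhlin, Rapid solution of integral equations of scattering theory in two dimensions, \emph{J. Comput. Phys.} 86 (1990), 414--439.

\bibitem{LS} M.~Taus, L.~Zepeda-N\'u\~nez, R.~J. Hewett and L.~Demanet, L-Sweeps: a scalable, parallel preconditioner for the high-frequency Helmholtz equation, \emph{J. Comput. Phys.} 420 (2020), 109706.

\bibitem{TW} A.~Toselli and O.~Widlund, \emph{Domain Decomposition Methods: Algorithms and Theory}, Springer, 2005.

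\bibitem{VS} E.~Vergini and M.~Saraceno, Calculation by scaling of highly excited states of billiards, \emph{Phys. Rev. E} 52 (1995), 2204--2207.

\bibitem{WN} M.~R. Wall and D.~Neuhauser, Extraction, through filter-diagonalization, of general quantum eigenvalues or classical normal mode frequencies from a small number of residues or a short-time segment of a signal. I, \emph{J. Chem. Phys.} 102 (1995), 8011--8022.

\bibitem{Ying} L.~Ying, Sparse Fourier transform via butterfly algorithm, \emph{SIAM J. Sci. Comput.} 31 (2009), 1678--1694.

\bibitem{YingDir} L.~Ying, Directional preconditioner for high frequency obstacle scattering, arXiv:1408.1578.

\bibitem{ZB} L.~Zhao and A.~Barnett, Robust and efficient solution of the drum problem via Nystr\"om approximation of the Fredholm determinant, \emph{SIAM J. Numer. Anal.} 53 (2015), 1984--2007.

\end{thebibliography}

\end{document}
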